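\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\theenumi}{\alph{enumi}}

\title{Sign uncertainty and the Airy function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The constants $\A_\pm(d)$ in the sign uncertainty principle of Bourgain, Clozel and Kahane are known to be asymptotic to $\sqrt d/\pi$. We determine $\A_\pm(d)^2$ up to an error that tends to zero. The second term has order $d^{1/3}$ and is governed by the first zero of the Airy function; the third is an explicit constant that distinguishes the two signs. We also determine the value of the Cohn--Elkies linear program for sphere packing up to a factor $1+o(1)$.
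\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The classical uncertainty principles of Heisenberg and Hardy limit how small a function and its Fourier transform can simultaneously be far from the origin. The principle of Bourgain, Clozel and Kahane \cite{BCK} limits their signs instead. We use the normalisation
\[
\widehat g(\xi)=\int_{\R^d}g(x)e^{-2\pi i\langle x,\xi\rangle}\dd x,
\]
and for continuous real-valued $g$ we put $A(g)=\inf\{r>0: g(x)\ge0\text{ for }|x|\ge r\}$. The principle reduces to the case $s=+1$ of the following problem (see \cite{GOS}). The case $s=-1$ is due to Cohn and Gon\c calves \cite{CG}.

\begin{problem}[$\pm1$ uncertainty principle]\label{prob}
For $s\in\{\pm1\}$, find the infimum $\A_s(d)$ of $A(g)$ over all non-zero real-valued $g\in L^1(\R^d)$ with $\widehat g=sg$ and $g(0)=0$.
\end{problem}

One may take $g$ radial. Indeed, if $A(g)<\infty$ and the average of $g$ over rotations vanishes, then $g$ and $\widehat g$ both have compact support, which is impossible.

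Exact values are rare. They include $\A_+(12)=\sqrt2$ \cite{CG}, and $\A_-(8)=\sqrt2$ and $\A_-(24)=2$, which come from sphere packing \cite{Via,CKMRV}. For large $d$, the bounds of \cite{BCK} place $\A_+(d)/\sqrt d$ asymptotically between $1/\sqrt{2\pi e}$ and $1/\sqrt{2\pi}$. Edwin \cite{Ed1} proved that $\A_s(d)\ge\sqrt d/(2\sqrt\pi)$ for $d\ge5$. Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini \cite{ACHLT} conjectured from numerical data that the true constant is $1/\pi$, and this was proved by OpenAI \cite[Chapter 1, Theorem 1.2]{OAI}:
\begin{equation}\label{oai}
\A_s(d)=\left(\frac1\pi+o(1)\right)\sqrt d .
\end{equation}
Since then, Lee \cite{Lee} has given an explicit upper bound for $\A_+(d)$ when $4\mid d$, and Edwin \cite{Ed2} has found the exponential rate of the best constant in the radial form of the inequality used in \cite{Ed1}. To our knowledge, the size of the error in \eqref{oai} was not known.

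We find the next two terms. Let $a=2.33810\ldots$ be the smallest positive zero of $\Ai(-X)$, and let
\[
J=\int_0^\infty\log\left(\frac{y\sinh^2y}{6(\sinh y-y)}\right)\frac{\cosh y}{\sinh^2y}\dd y\approx1.143 .
\]

\begin{theorem}\label{main}
For $s\in\{\pm1\}$, as $d\to\infty$,
\[
\pi^2\A_s(d)^2=d+a\left(\frac{4\pi^2d}{3}\right)^{1/3}-2J-2\log2-(1+s)\pi+o(1).
\]
\end{theorem}

The coefficient of $d^{1/3}$ is about $5.520$. In particular $\A_s(d)>\sqrt d/\pi$ for all large $d$. The theorem also gives $\A_-(d)^2-\A_+(d)^2\to2/\pi$. Although $\A_-(8)=\A_+(12)$, the shift in dimension between the two problems is therefore asymptotically $2\pi$, and $\A_+(d+6)<\A_-(d)<\A_+(d+7)$ for all large $d$.

Theorem \ref{main} follows from two matching bounds. Put
\[
r_s(d)=\frac{\sqrt d}{\pi}\exp\left(a\Bigl(\frac{\pi^2}{6d^2}\Bigr)^{1/3}-\frac{J+\log2+(1+s)\pi/2}{d}\right).
\]

\begin{theorem}\label{lower}
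Let $\delta>0$ and $s\in\{\pm1\}$. Then $\A_s(d)\ge e^{-\delta/d}r_s(d)$ for all large $d$.
\end{theorem}

\begin{theorem}\label{upper}
Let $\delta>0$. The following hold for all large $d$.
\begin{enumerate}
\item $\A_+(d)\le e^{\delta/d}r_+(d)$.
\item With $r=e^{\delta/d}r_-(d)$, there is a continuous integrable $f\colon\R^d\to\R$ such that
\begin{equation}\label{lp}
f(0)=\widehat f(0)>0,\qquad \widehat f\ge0,\qquad f(x)\le0\ \text{ for }|x|\ge r.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} under Theorems \ref{lower} and \ref{upper}]
Suppose $f$ satisfies \eqref{lp} for some $r$. Then $f$ is even, $\widehat f$ is integrable, and $g=\widehat f-f$ satisfies $\widehat g=-g$, $g(0)=0$ and $A(g)\le r$. Also $g\neq0$, as otherwise $f=\widehat f$ would have compact support. So $\A_-(d)\le r$. The two theorems now give $\A_s(d)=r_s(d)(1+o(1/d))$ for both signs. It remains to square and expand the exponential.
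\end{proof}

The conditions \eqref{lp} are those of the linear programming bound of Cohn and Elkies \cite{CE}, in the form given in \cite[Theorem 3.3]{CZ}. If they hold, every sphere packing in $\R^d$ has density at most $|B_1|(r/2)^d$, where $|B_1|$ is the volume of the unit ball. Let $\Delta_d^{LP}$ be the infimum of these bounds. The lower bound $\Delta_d^{LP}\ge\frac14(e/8)^{d/2}$ appears in \cite{Ed1}. It is shown in \cite[Chapter 1]{OAI} that $\Delta_d^{LP}=(e/2\pi)^{d/2}e^{o(d)}$, which improves the packing exponent of Kabatiansky and Levenshtein \cite{KL}. We identify the factor $e^{o(d)}$.

\begin{theorem}\label{lpthm}
As $d\to\infty$,
\[
\Delta_d^{LP}=(1+o(1))\,\frac{e^{-J}}{2\sqrt{\pi d}}\left(\frac{e}{2\pi}\right)^{d/2}\exp\left(a\Bigl(\frac{\pi^2d}{6}\Bigr)^{1/3}\right).
\]
In particular, the right-hand side bounds the density of every sphere packing in $\R^d$.
\end{theorem}

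\begin{proof}[Proof of Theorem \ref{lpthm} under Theorems \ref{lower} and \ref{upper}]
The infimum of the admissible $r$ is at least $\A_-(d)$, so it equals $r_-(d)(1+o(1/d))$. Now use $|B_1|\sim(\pi d)^{-1/2}(2\pi e/d)^{d/2}$.
\end{proof}

Cohn and Elkies conjectured that $\Delta_d^{LP}=|B_1|(\A_-(d)/2)^d$ (see \cite{CE,ACHLT}). Our results show that the ratio of the two sides tends to $1$. For comparison, the main term in Theorem \ref{lpthm} is about $0.93$, $0.278$ and $0.00226$ for $d=1,8,24$, where the true values are $1$, $0.254$ and $0.00193$ to the precision shown. The theorems themselves are purely asymptotic. We do not compute the dimension from which the bounds hold, and we leave the following open.

\begin{problem}
Find the order of the error term in Theorem \ref{main}. Is $\A_s(d)>\sqrt d/\pi$ for every $d\ge1$?
\end{problem}

We take two ideas from \cite{OAI}. The first is to bound the Mellin transform of an eigenfunction in a strip by the harmonic extension of its boundary bounds; Lemma \ref{mellin}(a) is a form of that argument. The second is to construct functions by prescribing their Mellin transforms, and to read off signs at a saddle point.

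The new step is to magnify a window of relative width $d^{-2/3}$ around the critical radius. There the problem becomes one about Airy transforms, which is solved exactly by a quadrature formula at the zeros of $\Ai$. Quadrature formulas and extremisers of the same shape are familiar from sign uncertainty for bandlimited functions \cite{GIT,CIR}. Radii outside the window contribute the constant $J$, through an outer function as in Szeg\H o's extremal problem. Section \ref{secpre} sets this up, and Sections \ref{seclow} and \ref{secup} prove Theorems \ref{lower} and \ref{upper}.

\section{Preliminaries}\label{secpre}
Throughout, $d$ is large and
\[
\eps=(6\pi/d)^{1/3},\qquad D=\pi/\eps,\qquad \rho=\eps^{-1/20},\qquad \Sigma=\{\zeta:0\le\Re\zeta\le D\}.
\]
For $\zeta\in\Sigma$ we write $u=\eps\zeta$, $w=\eps^{-1}\sin u$ and $H^*(\zeta)=H(D-\zeta)$. Note that $\Re w\ge0$ and $w^*=w$. For real $X$ we write $v=\eps^2X$. We put $\jb X=(1+|X|^2)^{1/2}$, and fix a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

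Constants do not depend on $d$. They may depend on fixed parameters such as $\delta,V,M,u_0$, on the order of a derivative, and on $N$, which denotes an arbitrarily large exponent. Standard facts on Airy and Bessel functions are taken from \cite[Chapters 9 and 10]{DLMF}.

\subsection{The Mellin transform}
For $|\Re u|<\pi$ let
\[
\ell(u)=\int_0^\infty(\sinh uk-uk)\frac{\beta(k)}{k^2}\dd k,\qquad
\beta(k)=\frac{6}{e^{\pi k}+1}\cdot\frac{2\pi k/d}{1-e^{-2\pi k/d}},
\]
and put $L(\zeta)=\eps^{-3}\ell(\eps\zeta)$ and $\Lambda(t)=iL(it)$. The function $\Lambda$ is real and odd. The second factor of $\beta$ is at least $1$ and equals $1+O(\eps^3k)$. Dropping it gives a function $\ell_0$ with $\ell_0'(u)=3\log\frac{\tan(u/2)}{u/2}$. For $P(y)=i\ell_0(iy)$ we have
\[
P'(y)=3\log\Bigl(\frac y2\coth\frac y2\Bigr)=\frac{y^2}4+O(y^4),\qquad P''(y)=\frac3y-\frac3{\sinh y}.
\]
On each strip $|\Re u|\le u_0<\pi$, the derivatives of $\ell$ of order at least two are bounded and lie within $O(\eps^3)$ of those of $\ell_0$. As $\ell$ is odd and $\ell'(0)=0$, it follows that
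\begin{align}
\Lambda^{(k)}(t)&=\eps^{k-3}P^{(k)}(\eps t)(1+O(\eps^3))&&(k=1,2,\ \eps t\text{ bounded}),\label{Lloc}\\
L'''(\zeta)&=\tfrac12+O(\eps^2\jb\zeta^2)&&(|\Re\zeta|\le1).\label{Lcubic}
\end{align}
Two integrations by parts give $\int_0^\infty\beta(k)\sin(yk)\dd k=3/y+O(y^{-2})$. Hence
\begin{equation}\label{Lglob}
\Lambda''(t)\asymp\frac{t}{1+\eps^2t^2},\qquad \Lambda'(t)\asymp\eps^{-2}\log(1+\eps^2t^2)\qquad(t>0).
\end{equation}
Since $\sinh r\ge r$ for $r\ge0$, the integral defining $\ell$ also gives
\begin{equation}\label{damp}
\bigl|e^{L(x+it)}\bigr|\le e^{L(x)-x\Lambda'(t)}\qquad(0\le x<D).
\end{equation}

Define $R_d$ by
\[
\log(\pi R_d^2)=\int_0^\infty\left(\frac{e^{-k}}k-\frac2{(e^{dk/2}+1)(1-e^{-k})}\right)\dd k.
\]
We have $\int_0^\infty\bigl(e^{-k}-2/(e^{dk/2}+1)\bigr)\dd k/k=\log(d/\pi)$ and $(1-e^{-k})^{-1}=k^{-1}+\frac12+O(k)$. Therefore
\begin{equation}\label{Rd}
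\log(\pi^2R_d^2/d)=-(2\log2)/d+O(d^{-2}).
\end{equation}
With $z=6\zeta/\eps^2$, a change of variable gives
\[
L(\zeta)=\int_0^\infty\frac{2\sinh(zk/2)-zk}{(e^{dk/2}+1)(1-e^{-k})}\frac{\textup{d}k}k .
\]
Now $2\sinh\frac{(d-z)k}2-2\sinh\frac{zk}2=(e^{dk/2}+1)(e^{-zk/2}-e^{-(d-z)k/2})$. Malmst\'en's formula $\log\Gamma(z)=\int_0^\infty\bigl((z-1)e^{-k}-\frac{e^{-k}-e^{-zk}}{1-e^{-k}}\bigr)\frac{\textup{d}k}k$ then yields
\begin{equation}\label{fe}
e^{L(D-\zeta)-L(\zeta)}=(\pi R_d^2)^{d/2-z}\frac{\Gamma(z/2)}{\Gamma((d-z)/2)}\qquad(0<\Re\zeta<D).
\end{equation}

We measure radii by the coordinate $X$ defined by $|x|=R_de^{\eps^2X/6}$. Put $\gamma=J/\pi$. By \eqref{Rd}, the radius $r_s(d)$ corresponds to
\begin{equation}\label{target}
X=a-\Bigl(\gamma+\frac{1+s}2\Bigr)\eps+O(\eps^4),
\end{equation}
and multiplying a radius by $e^{\pi\delta/d}$ adds $\delta\eps$ to $X$. So we must locate the last sign change to within $o(\eps)$.

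The \emph{profile} of a radial function $f$ is $\varphi_f(X)=\frac{\eps^2}6|S^{d-1}||x|^df(x)$. Thus $\varphi_f\dd X$ is the image of $f\dd x$. We set
\[
H_f(\zeta)=e^{-L(\zeta)}\int_\R e^{-\zeta X}\varphi_f(X)\dd X,\qquad
\T H(X)=\frac1{2\pi i}\int_{\Re\zeta=1}e^{\zeta X+L(\zeta)}H(\zeta)\dd\zeta .
\]
For $H$ bounded and holomorphic inside $\Sigma$, \eqref{Lglob} and \eqref{damp} show that $|\T H(X)|\le C\|H\|_\infty e^X$, and that the line can be moved to $\Re\zeta=x$ for $1/\rho\le x<D$. If $H$ is also continuous on $\Sigma$ and $O(\jb\zeta^{-2})$, it can be moved to $\Re\zeta=0$.

\begin{lemma}\label{mellin}
\begin{enumerate}
\item Let $g$ be radial with $\widehat g=sg$ and $\|g\|_{L^1}=1$. Then $H_g$ extends continuously to $\Sigma$, $H_g^*=sH_g$, $|H_g|\le1$ and $\varphi_g=\T H_g$.
\item Let $H$ be continuous on $\Sigma$, holomorphic inside, real on $[0,D]$, and $O(\jb\zeta^{-2})$ for the given $d$. Suppose $\T H$ and $\T H^*$ are integrable. Then the radial function $f$ with profile $\T H$ is real, continuous and integrable, $\widehat f$ has profile $\T H^*$, and $\widehat f(0)=H(0)$, $f(0)=H(D)$.
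\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of the Riesz kernel gives
\[
\int\widehat f(x)|x|^{z-d}\dd x=\pi^{d/2-z}\frac{\Gamma(z/2)}{\Gamma((d-z)/2)}\int f(x)|x|^{-z}\dd x .
\]
This holds for $0<\Re z<d$ when $f,\widehat f\in L^1$, and in Plancherel's sense on $\Re z=d/2$ for radial $f\in L^2$. By \eqref{fe} it says that $H_{\widehat f}=H_f^*$.

In (a), $H_g$ is continuous and $O(e^{C\jb\zeta^2})$ on the left half of $\Sigma$ for fixed $d$, hence on all of $\Sigma$ by symmetry. As $|e^{L(it)}|=1$, we have $|H_g|\le1$ on both edges. The Phragm\'en--Lindel\"of principle and Fourier inversion finish (a).

In (b), Plancherel's theorem on $\Re\zeta=D/2$ shows that $f\in L^2$ and $H_f=H$ on that line. So $\widehat f$ has profile $\T H^*$. Both functions are integrable, hence continuous. Inversion on $\Re\zeta=0$ gives $\int f=H(0)$ and $\int\widehat f=H^*(0)$.
\end{proof}

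We need one more function. Let $\omega(y)=\bigl(\sinh y/(2P''(y))\bigr)^{1/2}$, so that $\omega^2$ is the argument of the logarithm in $J$. Then $\omega$ is smooth and even, $\omega(0)=1\le\omega(y)\asymp\jb y^{1/2}e^{|y|/2}$, and all derivatives of $\log\omega$ of positive order are bounded. For $0<\Re u<\pi$ define
\[
\Omega(u)=\exp\left(\frac{\sin u}\pi\int_\R\frac{\log\omega(y)\cosh y}{\sinh^2y+\sin^2u}\dd y\right).
\]
This is the outer function of the half-plane, evaluated at $\sin u$. So $\log|\Omega|$ is the Poisson extension to the strip of the data $\log\omega$ on both edges. By boundary regularity, all derivatives of $\log\Omega$ of positive order are bounded on the closed strip. Moreover $|\Omega(u)|\asymp\omega(\Im u)$, and
\begin{equation}\label{Omega}
\Omega(\pi-u)=\Omega(u),\qquad|\Omega(iy)|=\omega(y),\qquad\Omega(0)=1,\qquad\Omega'(0)=\gamma .
\end{equation}

\subsection{The Airy model}
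By \eqref{Lcubic}, $L(\zeta)\to\zeta^3/12$ as $d\to\infty$. For $H$ bounded and holomorphic in $\Re\zeta>0$, define the entire function $\T_0H$ by replacing $L$ with $\zeta^3/12$ in $\T H$. With $E(X)=|\exp(-\frac43(-X)^{3/2})|$, we have
\begin{equation}\label{growth}
|\T_0H(X)|\le C\|H\|_\infty\jb X^{1/2}E(X)\qquad(X\in\mathbb C).
\end{equation}
To see this, put $\zeta_0=2(-X)^{1/2}$ and integrate along $\zeta=\zeta_0+\jb X^{-1}+it$. There
\[
\Re(\zeta X+\zeta^3/12)\le\log E(X)+O(1)-(t+\Im\zeta_0)^2/(4\jb X).
\]

Let $a=a_1<a_2<\cdots$ be the zeros of $\Ai(-X)$, and let $\sigma_0$ be the measure with mass $\Ai'(-a_k)^{-2}$ at each $a_k$. For $X\ge0$ write $\Ai(-X)=\mathcal M\sin(\vartheta/2)$ and $\Bi(-X)=\mathcal M\cos(\vartheta/2)$. Then $\mathcal M^2\vartheta'=2/\pi$. Also $\vartheta\sim\frac43X^{3/2}+\frac\pi2+{}$a series in odd powers of $X^{-3/2}$, which may be differentiated termwise. Since $\Ai'(-a_k)^2=\vartheta'(a_k)/2\pi$, Poisson summation gives
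\begin{equation}\label{comb}
\sigma_0=\sum_{n\in\mathbb Z}e^{in\vartheta(X)}\dd X\qquad\text{on }(0,\infty).
\end{equation}

We call the circle $|X|=r$ \emph{good} if $r$ is large and $\frac23r^{3/2}+\frac\pi4\in\pi(\mathbb Z+\frac12)$. On good circles $|\Ai(-X)|^2\asymp r^{-1/2}E(X)$.

\begin{lemma}\label{quad}
If $\varphi$ is entire and $|\varphi(X)|\le C\jb X^{-3/2}E(X)$, then $\int_\R\varphi\dd X=\int\varphi\dd\sigma_0$.
\end{lemma}

\begin{proof}
Let $m_\pm(X)=(\Ai\pm i\Bi)(-X)/(2\Ai(-X))$, so that $m_++m_-=1$. The functions $(\Ai\pm i\Bi)(x)$ are multiples of $\Ai(e^{\mp2\pi i/3}x)$. Hence $m_+=O(1/E)$ on the lower half of a good circle, and $m_-=O(1/E)$ on the upper half. Integrate $\varphi(m_++m_-)$ from $-r$ to $r$, passing above the $a_k$. Close the contour upwards for $m_-$ and downwards for $m_+$. The arcs contribute $O(r^{-1/2})$. By the Wronskian relation, $m_+$ has residue $i/(2\pi\Ai'(-a_k)^2)$ at $a_k$.
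\end{proof}

For $0\le\mu\le1$ put
\[
\psi(X)=\frac{\Ai(-X)}{X-a},\qquad\varphi_\mu(X)=(X-a-\mu)\psi(X)^2 .
\]
Lemma \ref{quad} gives $\int\psi^2=1$ and $\int\varphi_\mu=-\mu$. For $k=0,1,2$ let
\[
h_k(\zeta)=e^{-\zeta^3/12}\int_\R e^{-\zeta X}\frac{\Ai(-X)^2}{(X-a)^k}\dd X,\qquad H_\mu=h_1-\mu h_2 .
\]
Plancherel's theorem and $\int e^{\zeta x}\Ai(x)\dd x=e^{\zeta^3/3}$ give $h_0=(4\pi\zeta)^{-1/2}$. For $k=1,2$, the function $e^{a\zeta+\zeta^3/12}h_k$ has derivative $-e^{a\zeta+\zeta^3/12}h_{k-1}$, and it tends to $0$ at $i\infty$ by the Riemann--Lebesgue lemma. So $h_1$ and $h_2$ are entire functions of $\sqrt\zeta$. Rotating the path, first for $k=1$ and then for $k=2$, we get
\[
h_k(\zeta)=\int_\zeta^{e^{i\pi/4}\infty}e^{a(\xi-\zeta)+(\xi^3-\zeta^3)/12}h_{k-1}(\xi)\dd\xi .
\]
For $-\pi/24\le\arg\zeta\le13\pi/24$, use the path $\xi^3=\zeta^3+re^{3\pi i/4}$, $r\ge0$, on which $|\xi|\ge c|\zeta|$. Repeated integration by parts gives complete asymptotic expansions beginning
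\begin{equation}\label{hasym}
h_1(\zeta)=-\frac2{\sqrt\pi}\zeta^{-5/2}\bigl(1+O(\zeta^{-2})\bigr),\qquad h_2(\zeta)=\frac8{\sqrt\pi}\zeta^{-9/2}\bigl(1+O(\zeta^{-2})\bigr).
\end{equation}
By reflection and Cauchy's estimates, these hold with all derivatives in $\Re\zeta\ge0$. In particular $H_\mu$ is bounded there, $\T_0H_\mu=\varphi_\mu$, $H_\mu(0)=-\mu$ and $h_2(0)=1$.

\subsection{Oscillatory integrals}
Let $m\le\frac12$. We consider continuous functions $\alpha_0,q$ on $\R$ with $\alpha_0(-t)=\overline{\alpha_0(t)}$ and $q(-y)=\overline{q(y)}$, subject to two conditions.
\begin{itemize}
\item On $[0,\infty)$, $\alpha_0$ is a smooth function of $\sqrt t$. At infinity it has a termwise differentiable expansion $t^m(c_0+c_2t^{-2}+c_3t^{-3}+\cdots)$.
\item $q$ is smooth, $q(y)=1+O(y^2)$ near $0$, and $q$ and its derivatives are $O(e^{-c|y|}\cosh^{-m}y)$ for some $c>0$.
\end{itemize}
Put $\alpha(t)=\alpha_0(\eps^{-1}\sinh\eps t)\,q(\eps t)$ and
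\[
I(X)=\frac1{2\pi}\int_\R e^{i(tX-\Lambda(t))}\alpha(t)\dd t,\qquad I_0(X)=\frac1{2\pi}\int_\R e^{i(tX-t^3/12)}\alpha_0(t)\dd t,
\]
the latter as an oscillatory integral. Inserting the factors $\chi(|t|)$ and $1-\chi(t)$ defines $I^\flat$ and $I^\sharp$, with $I=I^\flat+2\Re I^\sharp$. We split $I_0$ in the same way.

For $X>0$ define $t_X>0$ and $y>0$ by $\Lambda'(t_X)=X$ and $P'(y)=v$. Put $\theta=Xt_X-\Lambda(t_X)$, so that $\theta'=t_X$. In the model these become $t_X=2\sqrt X$ and $\theta_0=\frac43X^{3/2}$. Finally let
\[
Q=q(y)\,\omega(y)\left(\frac{\sinh y}{2\sqrt v}\right)^{m-1/2}.
\]
This is a smooth function of $y$, and $Q=1+O(v)$ for bounded $v$.

\begin{lemma}\label{sp}
\begin{enumerate}
\item $I_0$ is bounded, and $I-I_0=O(\eps^2\rho^7)$ for $X\le2\rho$.
\item $I^\flat-I_0^\flat=O(\eps^2\jb X^{-2})$.
\item $I^\sharp=O(X^{m/2-1/4}\jb v^{-N})$ for $X\ge1$. Also $e^{-i\theta_0}I_0^\sharp$ has an asymptotic expansion in powers of $X^{-1/2}$, with leading term $c_0(\pi i)^{-1/2}(2\sqrt X)^{m-1/2}$.
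\item For fixed $V$ and $\rho\le X\le V\eps^{-2}$,
\[
e^{-i\theta}I^\sharp=Q\,e^{-i\theta_0}I_0^\sharp+O(\eps^2X^{m/2-1/4}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\alpha^{(k)}(t)=O(t^{m-k}e^{-c\eps t})$ for $t\ge1$, with a smaller $c$. Call a region \emph{non-stationary} if $|X-\Lambda'(t)|\ge c(|X|+\Lambda'(t))$ on it. By \eqref{Lglob}, each integration by parts on such a region gains a factor $t^{-1}(|X|+t^2)^{-1}$. It loses only powers of $\jb{\eps t}$, which the exponential absorbs. The same applies to the model.

For (b), \eqref{Lcubic} shows that on $|t|\le2$ the difference $e^{-i\Lambda}\alpha-e^{-it^3/12}\alpha_0$ is $\eps^2t^2$ times a uniformly smooth function of $\sqrt{|t|}$ on each side of $0$. Integrate by parts twice.

For the comparison in (a), cut off with $\chi(|t|/\rho)$. On $|t|\le2\rho$ the integrands differ by $O(\eps^2\rho^6)$. The rest is non-stationary and contributes $O(\rho^{-N})$. Boundedness of $I_0$ follows from (c) for $X\ge1$, and from non-stationarity of large $t$ for $X\le1$.

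Let $1\le X\le V\eps^{-2}$. Then $t_X\asymp\sqrt X$, and the region outside $[t_X/2,2t_X]$ contributes $O(X^{-N})$. Near $t_X$, rescale $t$ by $t_X$. The phase becomes $t_X^3$ times a function in a bounded subset of $C^\infty$, whose second derivative is bounded away from $0$. Stationary phase \cite[Theorem 7.7.5]{Hor} expands $e^{-i\theta}I^\sharp$ to any order. The term of index $0$ is $(2\pi i\Lambda''(t_X))^{-1/2}\alpha(t_X)$. The term of index $n$ is $t_X^{m-1/2-3n}$ times a universal polynomial in
\[
t^{k-m}\alpha^{(k)}(t),\qquad t^{k-3}\Lambda^{(k)}(t)\quad(k\ge2),\qquad(\Lambda''(t)/t)^{-1/2},
\]
evaluated at $t_X$. The same argument works in the model for all $X\ge1$. This proves (c), except for the bound on $I^\sharp$ when $v$ is large.

The displayed quantities and $t_X/(2\sqrt X)$ are within $O(v)$ of their values in the model, and $Q=1+O(v)$. So each term of index $n\ge1$ differs from $Q$ times its model by $O(vt_X^{m-7/2})$. In the term of index $0$, the part coming from $\alpha_0-c_0t^m$ similarly differs by $O(vt_X^{m-5/2})$. Both errors are $O(\eps^2t_X^{m-1/2})$. By \eqref{Lloc}, the part coming from $c_0t^m$ is $Q(1+O(\eps^3))$ times its model, up to an error $O(\eps^3t_X^{m-1/2})$. For $X\ge\rho$ the remainders are admissible once enough terms are taken. This proves (d).

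Finally let $v$ be large, and define $Y$ by $\Lambda'(2Y/\eps)=X/2$. Then $Y\ge e^{cv}$ by \eqref{Lglob}. The part of $I^\sharp$ cut off by $\chi(\eps t/Y)$ is non-stationary. In the rest, van der Corput's lemma bounds the contribution of $k\le\eps t\le k+1$ by $C\eps^{1/2-m}e^{-ck}$. Summing over $k\ge Y-1$ completes (c).
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{seclow}
We transplant the quadrature formula of Lemma \ref{quad} to dimension $d$. The harmonics $n=\pm1$ in \eqref{comb} are replaced by a function that annihilates every $s$-eigenfunction exactly. The higher harmonics are handled by the next lemma.

\begin{lemma}\label{harm}
Let $H$ be continuous on $\Sigma$ and holomorphic inside, with $|H|\le1$. On $[\rho,V\eps^{-2}]$ let $\Theta$ be smooth, with
\[
0<|\Theta|\le1,\qquad(\log\Theta)'=it_X+O(1),\qquad(\log\Theta)^{(k)}=O(X^{3/2-k})\quad(k\ge2).
\]
Suppose the distribution $\Pi=2\Re\sum_{n\ge2}\Theta^n$ is a measure with $|\Pi|([\rho,X])=O(X^{50})$. If $\chi_*$ is smooth, supported in this interval, and $\chi_*^{(k)}=O(X^{-k})$, then
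\[
\int\T H\cdot\chi_*\dd\Pi=O(\rho^{-N}).
\]
The same holds for $\T_0$, with $\Sigma$ replaced by $\Re\zeta\ge0$, the interval by $[\rho,\infty)$, and $t_X$ by $2\sqrt X$.
\end{lemma}

\begin{proof}
Use a partition of unity in $\log t_X$ to split $\chi_*$ into pieces supported where $T\le t_X\le\frac98T$. Here $T\asymp\sqrt X$ runs through a geometric progression. In the integral defining $\T H$, replace the segment $|\Im\zeta|\le\frac54T$ of the line $\Re\zeta=1$ by the other three sides of the rectangle $0\le\Re\zeta\le1$, $|\Im\zeta|\le\frac54T$.

On the support of the piece, $\Lambda'(\frac54T)-X\ge cT^2$. By \eqref{Lglob} and \eqref{damp}, the two remaining rays contribute $O(Te^{-cT^2})$ to $\T H(X)$. This is negligible against $|\Pi|$.

On the three sides, \eqref{damp} gives $|e^{\zeta X+L(\zeta)}H(\zeta)|\le C$. For such $\zeta$ and $n\ge2$, the phase $\zeta X+n\log\Theta$ has $X$-derivative of modulus at least $nT/4$, and its $k$th derivative is $O(nT^{3-2k})$. So each integration by parts in $X$ gains a factor $(nT^3)^{-1}$. The conjugate terms are treated in the same way. Integrate over $\zeta$, and sum over $n$ and $T\ge c\sqrt\rho$.
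\end{proof}

Next we construct the first harmonic in the model. We claim that there is a finite real linear combination $K_0(\zeta)$ of the functions $(1+\zeta)^{1/2-k}$, $k\ge0$, such that $\alpha_0(t)=K_0(-it)$ is admissible in Lemma \ref{sp} with $m=\frac12$, and
\begin{equation}\label{K0}
I_0^\sharp(X)=e^{i\vartheta(X)}+O(X^{-50})\qquad(X\ge1).
\end{equation}
Put $\lambda=8iX^{3/2}$. The substitution $t=2\sqrt X(1+r)$ turns $i(tX-t^3/12)$ into $i\theta_0-\lambda(r^2/4+r^3/12)$. So for the amplitude $(-it)^{1/2-3k}$, the expansion of $I_0^\sharp$ is $-i\pi^{-1/2}e^{i\theta_0}\lambda^{-k}$ times a real series in $1/\lambda$ with constant term $1$. The expansion of $e^{i\vartheta}$ is $ie^{i\theta_0}$ times a series of the same kind. Solving a triangular system, we find a real combination of the powers $\zeta^{1/2-3k}$ that gives \eqref{K0}. Re-expanding it in powers of $1+\zeta$, up to an error $O(\zeta^{-110})$, gives $K_0$.

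Write $\eta_0$ for the corresponding $I_0$. As $\alpha_0$ is smooth, $I_0^\flat$ is a Schwartz function. Hence $\eta_0=2\cos\vartheta+O(X^{-50})$ for $X\ge1$.

\begin{lemma}\label{local}
If $H$ is holomorphic in $\Re\zeta>0$ and $|H|\le1$, then
\[
\int\T_0H(X)\,\chi(X/\rho)\,\bigl(\textup{d}\sigma_0-(1+\eta_0)\dd X\bigr)=O(\eps^2),
\]
uniformly in $H$.
\end{lemma}

\begin{proof}
By \eqref{growth} and dominated convergence, it suffices to treat $H(\zeta+r)e^{-r\sqrt{1+\zeta}}$ for small $r>0$. So assume that $H$ and all its derivatives decay rapidly in $\Re\zeta\ge0$. Since $X\,\T_0H=-\T_0[H'+\zeta^2H/4]$, \eqref{growth} shows that Lemma \ref{quad} applies to $\T_0H$. Also
\[
\int\T_0H\cdot\eta_0\dd X=\frac1{2\pi}\int_\R H(it)K_0(it)\dd t=0,
\]
as one sees by moving the line to the right. So the integral in the statement vanishes without the cutoff.

It remains to bound the integral with the factor $1-\chi(X/\rho)$. By \eqref{comb}, on $[\rho,\infty)$ the measure is $2\Re\sum_{n\ge2}e^{in\vartheta}+O(X^{-50})$. Lemma \ref{harm} handles the sum and \eqref{growth} handles the error. Both bounds use only $|H|\le1$.
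\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Fix $\delta>0$ and put
\[
U(u)=\frac{\tan(\pi/4-u/2)^{(1+s)/2}}{\Omega(u)(1+\delta\sin u)},\qquad\tau=U'(0)=-\gamma-\frac{1+s}2-\delta<0 .
\]
Let $g$ be radial and admissible in Problem \ref{prob}, with $\|g\|_{L^1}=1$. Set
\[
\varphi(X)=\varphi_g(X+\tau\eps)=\T H(X),\qquad H=e^{\tau\eps\zeta}H_g .
\]
Then $|H|\le1$, $\int|\varphi|=1$ and $\int\varphi=0$. Suppose that for arbitrarily large $d$ there is such a $g$ with
\begin{equation}\label{assume}
\varphi\ge0\quad\text{on }[a-\delta\eps,\infty).
\end{equation}
In view of \eqref{target}, and since $\delta$ is arbitrary, it suffices to reach a contradiction.

\emph{Step 1: an exact annihilator.} The function $K(\zeta)=K_0(w)U(u)$ is holomorphic and exponentially decaying in $\Sigma$, and $K^*=-sK$. Let $\eta$ be the integral $I$ with $\alpha_0(t)=K_0(-it)$ and $q(y)=U(-iy)e^{i\tau y}$. By Fubini's theorem,
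\[
\int\varphi\eta\dd X=\frac1{2\pi}\int_\R H_g(it)K(it)\dd t=0 .
\]
Indeed, the line can be moved to $\Re\zeta=D/2$, and $(H_gK)^*=-H_gK$.

By Lemma \ref{sp}(b),(c), we can fix $V$ so that $|\eta|\le1$ for $v\ge V$. On $[\rho,2V\eps^{-2}]$ put $\Theta=Qe^{i(\theta-\theta_0+\vartheta)}$. Lemma \ref{sp}(b),(d) and \eqref{K0} give $\eta=2\Re\Theta+O(\eps^2)$ there. By \eqref{Omega},
\[
|\Theta|=|U(iy)|\,\omega(y)=(1+\delta^2\sinh^2y)^{-1/2}\le1-c\eps^2 .
\]
So $\Pi=2\Re\sum_{n\ge2}\Theta^n$ is a function of size $O(\eps^{-2})=O(X^{40})$. The conditions on $\log\Theta$ in Lemma \ref{harm} hold, because $\theta'=t_X$ and because $Q$ and $\eps t_X$ are uniformly smooth functions of $\sqrt v$. Moreover
\[
1+\eta+\Pi=\frac{1-|\Theta|^2}{|1-\Theta|^2}+O(\eps^2)\ge-C\eps^2 .
\]

\emph{Step 2: an approximate quadrature formula.} Write $\chi_\rho=\chi(X/\rho)$ and define
\[
\textup{d}\sigma=\chi_\rho\dd\sigma_0+(1-\chi_\rho)\bigl(1+\eta+\chi(v/V)\Pi\bigr)\dd X .
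\]
The second part is supported in $[\rho,\infty)$ and has density at least $-C\eps^2$. So \eqref{assume} gives
\begin{equation}\label{below}
\int\varphi\dd\sigma\ge\int\varphi\chi_\rho\dd\sigma_0-C\eps^2 .
\end{equation}
On the other hand, $\int\varphi(1+\eta)\dd X=0$. Lemma \ref{harm} and then Lemma \ref{sp}(a) give
\begin{equation}\label{above}
\int\varphi\dd\sigma=\int\varphi\chi_\rho\bigl(\textup{d}\sigma_0-(1+\eta_0)\dd X\bigr)+O(\eps^2\rho^7).
\end{equation}

Let $\widetilde H(\zeta)=H\bigl(\frac2\eps\arctan\frac{\eps\zeta}2\bigr)$, which is holomorphic and bounded by $1$ in $\Re\zeta>0$. Compute $\T H$ and $\T_0\widetilde H$ on the line $\Re\zeta=1/\rho$. For $|\Im\zeta|\le\rho$, Cauchy's estimate gives $\widetilde H-H=O(\eps^2\rho^4)$, and \eqref{Lcubic} gives $L-\zeta^3/12=O(\eps^2\rho^5)$. The rest of the line contributes $O(\rho^{-N}e^{X/\rho})$, by \eqref{Lglob} and \eqref{damp}. Hence
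\[
|\varphi(X)-\T_0\widetilde H(X)|\le C\eps^2\rho^6e^{X/\rho}.
\]
Since $\eta_0$ is bounded and $\sigma_0([0,2\rho])=O(\rho)$, replacing $\varphi$ by $\T_0\widetilde H$ on the right of \eqref{above} costs $O(\eps^2\rho^7)$. Lemma \ref{local} then gives $\int\varphi\dd\sigma=O(\eps^2\rho^7)=O(\eps^{3/2})$. With \eqref{below}, for each fixed $k$,
\begin{equation}\label{nodes}
0\le\varphi(a_k)\le C_k\eps^{3/2}.
\end{equation}

\emph{Step 3: the limit.} Along a subsequence, $H$ converges locally uniformly in $\Re\zeta>0$ to some $H_\infty$. By dominated convergence, $\varphi\to\varphi_\infty=\T_0H_\infty$ in $C^1_{\mathrm{loc}}(\R)$. The negative part of $\varphi$ has mass $\frac12$ and lies in $(-\infty,a]$, where $|\varphi|\le Ce^X$. So $\varphi_\infty\not\equiv0$. It is integrable by Fatou's lemma, and non-negative on $[a,\infty)$. By \eqref{nodes} it vanishes at every $a_k$, to second order when $k\ge2$.

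Thus $\varphi_\infty/\varphi_0$ is entire, where $\varphi_0=\Ai(-X)^2/(X-a)$. By \eqref{growth} it is polynomially bounded on good circles, so it is a polynomial. As $X\varphi_0\notin L^1$, it is a constant, necessarily positive. Hence $\varphi_\infty'(a)>0$, and for large $d$ in the subsequence
\[
\varphi(a)\ge\varphi(a-\delta\eps)+c\delta\eps\ge c\delta\eps .
\]
This contradicts \eqref{nodes}.
\end{proof}

\section{Proof of Theorem \ref{upper}}\label{secup}
We transplant the model function $\varphi_\mu$, and then add a slowly varying term that covers its oscillation for large $X$. Fix $\delta>0$. Let
\[
S_0=\Omega(u)(1+\sin u),\qquad S_1=\Omega(u)\cos^2(u/2),\qquad S_2=\Omega(u)/\cos^2(u/2),
\]
so that $S_0'(0)=\gamma+1$ and $S_1'(0)=S_2'(0)=\gamma$. For $0\le\mu\le1$ the main terms are
\[
G_0=H_\mu(w)S_0,\qquad G_1=H_\mu(w)S_1,\qquad G_2=-G_1^*=-\tfrac14\eps^2w^2H_\mu(w)S_2 .
\]
They decay exponentially in $\Sigma$, and $G_0^*=G_0$. Put $\Phi_k(X)=\T G_k(X-S_k'(0)\eps)$.

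Let $\kappa(v)=v^{-1/2}(1+v)^{-1}$, so that $\int_0^\infty\kappa=\pi$. With $P'(y)=v$ as before, define
\[
p_0(v)=\frac{2\cosh y}{\pi P''(y)\sinh^2y}-\frac1{2\pi v^{3/2}},\qquad p_2(v)=\frac1{2\pi P''(y)\cosh^2(y/2)},\qquad p_1=p_0-p_2 .
\]
Each ratio $p_k/\kappa$ is continuous, with finite limits at $0$ and $\infty$. We have $\textup{d}v=P''(y)\dd y$, and $2\sqrt v=y+O(y^3)$ near $0$. Therefore
\begin{equation}\label{masses}
\int_0^\infty p_0=\lim_{y\to0}\left(\frac2{\pi\sinh y}-\frac1{\pi\sqrt v}\right)=0,\qquad\int_0^\infty p_2=\frac1\pi,\qquad\int_0^\infty p_1=-\frac1\pi .
\end{equation}

\begin{lemma}\label{mainterms}
The following hold uniformly in $\mu$ and $X$ as $d\to\infty$. For $X\le2\rho$, both $\Phi_0$ and $\Phi_1$ equal $\varphi_\mu+O(\eps^2\rho^7)$, and $\Phi_2=O(\eps^2)$. For $X\ge\rho$ and $k=0,1,2$, we have $\Phi_k=O(X^{-3/2})$ and
\[
\Phi_k(X)\ge-\eps^3\bigl(p_k(v)+o(\kappa(v))\bigr).
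\]
\end{lemma}

\begin{proof}
Take $q(y)=S_k(iy)e^{-iS_k'(0)y}$ in Lemma \ref{sp}. For $k=0,1$ we have $\Phi_k=I$ and $I_0=\varphi_\mu$, with $\alpha_0(t)=H_\mu(it)$ and $m=-\frac52$. For $k=2$ we have $\Phi_2=\eps^2I$, with $\alpha_0(t)=\frac14t^2H_\mu(it)$ and $m=-\frac12$. The estimates are uniform because $\alpha_0$ is affine in $\mu$. Part (a) of that lemma gives the claims for $X\le2\rho$.

Let $k\in\{0,1\}$ and $X\ge\rho$. We have $\varphi_\mu=e_\mu(1-\cos\vartheta)$, where
\[
e_\mu=\frac{\mathcal M^2(X-a-\mu)}{2(X-a)^2}=\frac{X^{-3/2}}{2\pi}+O(X^{-5/2}).
\]
The functions $e_\mu$, $e^{i(\vartheta-\theta_0)}$ and $e^{-i\theta_0}I_0^\sharp$ have asymptotic expansions in powers of $X^{-1/2}$. So does $I_0^\flat$, which is the Fourier transform of a compactly supported function with an algebraic singularity at $0$. Comparing the oscillating and non-oscillating parts of $\varphi_\mu=I_0^\flat+2\Re I_0^\sharp$, we find that both $I_0^\flat$ and $2|I_0^\sharp|$ equal $e_\mu+O(X^{-N})$. For $v\le V$, Lemma \ref{sp}(b),(d) and $1-|Q|=O(v)$ now give
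\[
\Phi_k\ge e_\mu(1-|Q|)-C\eps^2X^{-3/2}\ge\frac{1-|Q|}{2\pi X^{3/2}}-C\eps^2X^{-3/2}.
\]
By \eqref{Omega}, $|q|/\omega$ equals $\cosh y$ for $k=0$ and $\cosh y-\sinh^2(y/2)$ for $k=1$. Substituting in the definition of $Q$ shows that the first term on the right is $-\eps^3p_k(v)$. The second is $O(\eps^3\kappa(v)/X)$.

For $v\ge V$, Lemma \ref{sp}(b),(c) show that both $\Phi_k$ and $-\eps^3p_k(v)$ equal $\frac1{2\pi}X^{-3/2}(1+o(1)+O(1/v))$, with constants independent of $V\ge1$. Since $V$ can be taken arbitrarily large, the claim follows.

For $k=2$, the amplitude $\alpha_0$ has a locally bounded second derivative, so $I^\flat=O(X^{-2})$. For $v\le V$, Lemma \ref{sp}(c),(d) give
\[
2\eps^2|I^\sharp|=\frac{\eps^2|Q|}{2\pi\sqrt X}(1+o(1))=\eps^3p_2(v)(1+o(1)).
\]
For $v\ge V$, both sides are $O(\eps^3\kappa(v)/v)$, and we conclude as before.
\end{proof}

For $k=0,1,2$, let $\nu_k$ be the signed measure on $[0,\infty)$ with an atom of mass $\delta\eps$ at $0$ and density $\eps^3(p_k+\delta\kappa)(\eps^2X)$. The correction terms are
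\[
W_k(\zeta)=b(\zeta)\int e^{-\zeta X}\dd\nu_k(X),\qquad b(\zeta)=h_2(\zeta)e^{-\sqrt\zeta}.
\]
Thus
\begin{equation}\label{W}
W_k(0)=\eps\Bigl(\int_0^\infty p_k+(1+\pi)\delta\Bigr),\qquad|W_k(\zeta)|\le C\eps\jb\zeta^{-9/2}e^{-\Re\sqrt\zeta}.
\end{equation}

\begin{lemma}\label{corr}
We have $\T W_k=O(\jb X^{-3/2})$ and $\T W_k^*=O(\eps^N\jb X^{-2})$. For fixed $M$ and large $d$,
\begin{align*}
c\eps\jb X^{-3/2}\le\T W_k(X)&\le C\eps&&(-M\le X\le2\rho),\\
\T W_k(X)&\ge\eps^3\bigl(p_k(v)+\delta\kappa(v)-o(\kappa(v))\bigr)&&(X\ge\rho/2).
\end{align*}
These bounds persist if the argument of $\T W_k$ is shifted by $O(\eps)$, with $\rho$ in place of $2\rho$ and $\rho/2$.
\end{lemma}

\begin{proof}
The bound for $\T W_k^*$ follows from \eqref{W}, Cauchy's estimates and two integrations by parts on the imaginary axis.

The function $e^{-\sqrt\zeta}$ is the Laplace transform of the probability density $(4\pi X^3)^{-1/2}e^{-1/4X}$ on $(0,\infty)$. So $\T_0b$ is the convolution of this density with $\psi^2$. It is positive, it is $O(\jb X^{-3/2})$, and it is at least $c\jb X^{-3/2}$ on $[-M,\infty)$. By \eqref{Lcubic}, the function $(e^{-i\Lambda(t)}-e^{-it^3/12})b(it)$ and its first two derivatives have $L^1$ norm $O(\eps^2)$. Hence
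\[
\T b=\T_0b+O(\eps^2\jb X^{-2}),\qquad\int\T b=b(0)=1 .
\]

Now $\T W_k=\nu_k*\T b$. The atom contributes $\delta\eps\T b$, which is comparable to $\eps\jb X^{-3/2}$ on $[-M,\infty)$. The density is $O(\eps^2X^{-1/2})$, so it contributes $O(\eps^2)$ everywhere. This proves the first displayed line.

For $X\ge\rho/2$, fix a small $r>0$ and integrate the density at $Y$ against $\T b(X-Y)$. The function $p_k/\kappa$ is uniformly continuous in $\log v$. So the range $|Y-X|\le rX$ gives $\eps^3(p_k+\delta\kappa)(v)$, with an error that is an arbitrarily small multiple of $\eps^3\kappa(v)$ once $r$ is small and $d$ is large. The rest of $[0,2X]$ gives $O_r(X^{-3/2}\eps\min(1,\sqrt v))$, and the range $Y\ge2X$ gives $O(X^{-1/2}\eps^3\kappa(v))$. Both are $o(\eps^3\kappa(v))$. This proves the second line. Together with $|\T W_k|\le Ce^X$ and $\eps^3\kappa(v)\le X^{-3/2}$, these estimates also give $\T W_k=O(\jb X^{-3/2})$. The last assertion follows from the same uniform continuity.
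\end{proof}

We have $\varphi_\mu\ge0$ on $[a+\mu,\infty)$ and $\eps^2\rho^7=o(\eps\rho^{-3/2})$. So the two lemmas show that, for large $d$ and any $l\in\{0,1,2\}$,
\begin{equation}\label{pos}
\begin{aligned}
\T[G_k+W_k\pm W_l^*](X)&>0&&\text{for }X\ge a+\mu-S_k'(0)\eps\quad(k=0,1),\\
\T[G_2+W_2\pm W_l^*](X)&>0&&\text{for }X\ge-M,
\end{aligned}
\end{equation}
where $M$ is any fixed number. All these functions are integrable.

\begin{proof}[Proof of Theorem \ref{upper}(a)]
Let $H=G_0+W_0+W_0^*$ and $\mu=W_0(0)+W_0(D)$. Then $H^*=H$ and $H(0)=0$. By \eqref{masses} and \eqref{W}, $\mu=(1+\pi)\delta\eps+O(\eps^N)$. By Lemma \ref{mellin}(b) and \eqref{pos}, $\T H$ is the profile of an admissible $+1$ eigenfunction that is positive for $X\ge a+\mu-(\gamma+1)\eps$. Compare with \eqref{target}, and recall that $\delta$ is arbitrary.
\end{proof}

For part (b) we must also control signs for negative $X$, where the profiles are very small.

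\begin{lemma}\label{saddle}
Given $u_0<\pi$ and $C_0$, there is $x_0$ such that the following holds for large $d$. Let $H$ be bounded and holomorphic inside $\Sigma$, and real on $(0,D)$. Suppose that $x_0\le x\le u_0/\eps$, that $H(x)>0$, and that $|H(\zeta)|\le C_0H(x)$ for $|\Re\zeta-x|\le1$. Then $\T H(-L'(x))>0$.
\end{lemma}

\begin{proof}
Moving the line to $\Re\zeta=x$, we see that $\T H(-L'(x))$ is a positive multiple of
\[
\int_\R e^{L(x+it)-L(x)-itL'(x)}\frac{H(x+it)}{H(x)}\dd t .
\]
Put $t=r/\sqrt{L''(x)}$. We have $L''(x)\asymp x$ and $L'''=O(1)$ on the line, and $H(x+it)/H(x)=1+O(|t|)$ by Cauchy's estimate. So the integrand tends to $e^{-r^2/2}$ as $x\to\infty$, uniformly in $d$ and $H$ for bounded $r$. By \eqref{damp}, \eqref{Lglob} and Bernoulli's inequality, it is dominated by $C_0/(1+cr^2)$. The integral is real, so it is positive for large $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}(b)]
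Let
\[
H=-G_1-W_1+W_2^*,\qquad\text{so that}\qquad H^*=G_2+W_2-W_1^* .
\]
Since $G_1(0)=-\mu$ and $G_1(D)=0$, there is a unique $\mu$ with $H(0)=H(D)$. By \eqref{masses} and \eqref{W},
\[
\mu=2(1+\pi)\delta\eps+O(\eps^N),\qquad H(0)=H(D)\ge\eps/\pi .
\]
Let $f$ be given by Lemma \ref{mellin}(b), and put $X_*=a+\mu-\gamma\eps$. Then $f(0)=\widehat f(0)\ge\eps/\pi$. By \eqref{pos}, $f\le0$ for $X\ge X_*$, and $\widehat f>0$ for $X\ge-M$. In view of \eqref{target}, it remains to prove that $\widehat f\ge0$ for $X\le-M$, for one fixed $M$.

\emph{The range $-15\eps^{-2}\le X\le-M$.} Fix $u_0<\pi$ with $\ell_0'(u_0)\ge15$. Let $x\le u_0/\eps$ be large and $|\Re\zeta-x|\le1$. Then $w(x)\asymp x$ and $|w(\zeta)|\ge cx\cosh(\Im u)$. By \eqref{hasym} and $|\Omega(u)|\asymp\omega(\Im u)$,
\[
|G_1(\zeta)|\le Cx^{-5/2}\le-C'G_1(x),\qquad|G_2(\zeta)|\le C\eps^2x^{-1/2}\le C'G_2(x).
\]
By \eqref{W}, $W_1(\zeta)=O(\eps x^{-9/2})$ and $W_k^*(\zeta)=O(\eps^N)$. Since $\nu_2$ is a positive measure, $W_2(x)\ge\delta\eps b(x)$, and so $|W_2(\zeta)|\le CW_2(x)$. Thus Lemma \ref{saddle} applies to both $H$ and $H^*$. As $L'(u_0/\eps)\ge15\eps^{-2}$ and $L'(x_0)=O(1)$, there is a fixed $M$ such that $f>0$ and $\widehat f>0$ in this range.

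\emph{The range $X\le-15\eps^{-2}$.} We first record three facts about $\varphi_f$.
\begin{itemize}
\item On $[-M,X_*]$, Lemmas \ref{mainterms} and \ref{corr} give $\varphi_f=(X_*-X)\psi(X+\gamma\eps)^2+O(\eps)$, and $\psi$ has no zeros up to $a+1$. Hence $\varphi_f\ge0$ on $[-\eps^{-2},X_*-C_1\eps]$ for some $C_1$.
\item The same formula shows that $|\varphi_f|$ has mass $O(\eps^2)$ on $[X_*-C_1\eps,X_*]$.
\item Moving the line in $\T H$ to $\Re\zeta=1/\eps$ and using $\ell(1)<\frac12$, we see that $|\varphi_f|$ has mass $O(e^{-d/40})$ on $(-\infty,-\eps^{-2}]$.
\end{itemize}

We have $\widehat f(\xi)=\int f(x)j(2\pi|\xi||x|)\dd x$, where $\lambda=d/2-1$ and
\[
j(z)=\Gamma(\lambda+1)(2/z)^\lambda J_\lambda(z)=\prod_{k\ge1}(1-z^2/z_k^2).
\]
Here the positive zeros satisfy $z_k>\lambda$ and $\sum z_k^{-2}=1/(2d)$. So $j$ decreases on $[0,\lambda]$, and $0\le-(\log j)'\le2z/d$ on $[0,\lambda/2]$. For $z\ge\lambda$, the bound $|J_\lambda|\le1$ and Stirling's formula give $|j(z)|\le e^{-d/10}$.

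Let $r_*$ be the radius corresponding to $X_*$. Suppose $|\xi|\le R_de^{-5/2}$, which is the range in question. Put $z_*=2\pi|\xi|r_*$ and $j_*=j(z_*)$. Then $z_*\le d/10$, so $j_*\ge e^{-d/100}$. It follows that $j\ge j_*$ on $[0,z_*]$ and $j\le j_*$ on $[z_*,\infty)$. Now
\[
\widehat f(\xi)=j_*\widehat f(0)+\int f(x)\bigl(j(2\pi|\xi||x|)-j_*\bigr)\dd x .
\]
The integrand is non-negative for $X\ge X_*$ and for $-\eps^{-2}\le X\le X_*-C_1\eps$. On $[X_*-C_1\eps,X_*]$ the argument of $j$ varies by $O(d\eps^3)=O(1)$, so $j\le Cj_*$ there. Since $|j|\le1$ everywhere, we obtain
\[
\widehat f(\xi)\ge j_*\bigl(\eps/\pi-C\eps^2\bigr)-Ce^{-d/40}>0
\]
for large $d$. This completes the proof of Theorem \ref{upper}.
\end{proof}

\end{document}
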